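# Soliton resolution outside the sound cone for small solutions of the Hamiltonian abcd Boussinesq system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently small finite-energy solution of the Hamiltonian abcd Boussinesq system resolves, outside the sound cone, into a sum of decoupled solitary waves. We assume no decay, no symmetry and no closeness to a multi-soliton, and the convergence holds in continuous time. We also prove that long waves of elevation do produce a solitary wave, and that the small solitary waves are orbitally and asymptotically stable.

## 1. Results

After scaling $b=d$ to $1$, the Hamiltonian abcd system of Bona, Chen and Saut [BCS] for $U=(\eta,u)$ reads
$$
(1-\partial_x^2)\eta_t+\partial_x(u-\alpha u_{xx}+\eta u)=0,\qquad
(1-\partial_x^2)u_t+\partial_x(\eta-\gamma\eta_{xx}+\tfrac12u^2)=0. \tag{1.1}
$$
Here $\alpha=-a/b$ and $\gamma=-c/b$. We assume
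$$\alpha,\gamma>0,\qquad \nu:=1-\tfrac12(\alpha+\gamma)>0 .$$
The last condition means $a+b+c+d>0$. It holds for all the physical parameters of [KMPP], and also with surface tension below $1/3$. From now on the letters $a,b,c$ have other meanings.

Small data in $H^1=H^1\times H^1$ give global solutions with $\|U(t)\|_{H^1}\lesssim\|U(0)\|_{H^1}$ [BCS]. Linear waves have group speed at most $1$. For $1<|c|<c_*$ there are solitary waves $\Phi_c(x-ct)$ with $\|\Phi_c\|_{H^1}^2\approx(|c|-1)^{3/2}$ (Lemma 2.1; compare [BC]). So smallness neither excludes solitary waves nor bounds their number.

**Previous results.** Kwak, Muñoz, Poblete and Pozo [KMPP] proved that small solutions decay on $|x|\lesssim t/\log^2t$ in a strongly dispersive range of parameters. Kwak and Muñoz [KM] enlarged the range and the regions of decay. They also proved decay in exterior regions $|x|>st$, for data that are small *depending on $s$*. These theorems cover only regions free of solitary waves.

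Nonlinear stability of abcd solitary waves is known for subsonic waves with strong surface tension [CNS, CQS]. Asymptotic stability is known for the integrable Kaup–Broer–Kupershmidt system [MaM]. For the supersonic waves of (1.1) the energy–momentum functional is infinitely indefinite, so the variational method fails.

For non-integrable equations of KdV type, the asymptotic decompositions known to me start near a soliton or an ordered sum of solitons [PW, MM, MMT, FP, Mi, MPQ]. For general data, KdV approximation theorems hold on bounded or logarithmically long KdV times [BCL, HJ]. Resolution for general data is known for integrable equations such as KdV [ES] and Benjamin–Ono [GGM], and for radial energy-critical waves [DKM, JL].

**New results.**

**Theorem 1 (resolution).** There is $\varepsilon_0=\varepsilon_0(\alpha,\gamma)>0$ with the following property. Let $U$ solve (1.1) with $\|U(0)\|_{H^1}\le\varepsilon_0$. Then there is an at most countable, possibly empty, family of speeds $c_j$ with $1<|c_j|<c_*$ and of $C^1$ paths $x_j(t)$ such that
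$$\sum_j\|\Phi_{c_j}\|_{H^1}^2\lesssim\|U(0)\|_{H^1}^2,\qquad x_j'(t)\to c_j,\qquad |x_j(t)-x_k(t)|\to\infty\quad(j\ne k),$$
and for **every** $s>1$,
$$\lim_{t\to\infty}\Big\|U(t)-\sum_{|c_j|\ge s}\Phi_{c_j}(\cdot-x_j(t))\Big\|_{H^1(|x|>st)}=0 .$$
The last sum is finite.

**Theorem 2 (solitary waves do emerge).** Let $r_0\in H^1(\mathbb R)$, and suppose $-\partial_x^2-r_0$ has lowest eigenvalue $-K^2<0$. This holds, for example, if $0\le r_0\not\equiv0$. Take $\eta(0,x)=u(0,x)=4\nu\kappa^2r_0(\kappa x)$. For small $\kappa$ the family in Theorem 1 is nonempty, and
$$\liminf_{\kappa\to0}\frac{\max_jc_j-1}{\nu\kappa^2}\ge4K^2 .$$
The right side is the speed predicted by KdV.

**Theorem 3 (stability).** Let $c>1$ be close to $1$. If $d=\|U(0)-\Phi_c\|_{H^1}$ is small enough, then $\sup_t\inf_y\|U(t)-\Phi_c(\cdot-y)\|_{H^1}\le C_cd$. Moreover $U(t,x(t)+\cdot)\to\Phi_{c_+}$ in $H^1_{loc}$ as $t\to\infty$, where $x'(t)\to c_+$ and $|c_+-c|\le C_cd$.

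To my knowledge, Theorem 1 is the first resolution theorem on a whole ball around zero in the energy space for a long-wave model that is not known to be integrable. It does not describe the solution inside the cone. It does not assert that the speeds are distinct or finite in number.

**Plan.** We look at the solution on the largest KdV scale $\kappa$ at which energy keeps outrunning sound. An a priori estimate controls the solution *behind* any point ahead of which it has bounded energy. This produces KdV limits, possibly of infinite mass (§3). The Lax pair shows that a soliton appears at the front of such a limit (§4). For the abcd system itself, a leading solitary wave cannot be slowed down by what lies behind it (§5). An extremal leading wave therefore persists forever (§6). We subtract it and repeat (§7).

The argument borrows local smoothing from Kato [Ka], monotonicity from Martel and Merle [MM], and the weighted mass identity from Muñoz and Ponce [MP]. It also uses Mizumachi's splitting of the remainder [Mi] and the transfer of estimates from KdV of Friesecke and Pego [FP]. For Weyl functions and reflectionless limits under KdV, compare [Ry, Ko]. We use standard Weyl theory [Te] and the linear stability theorem of Pego and Weinstein, which is stated in §5.

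## 2. Set-up

### Rescaling

For $\kappa>0$ write the solution as $4\nu\kappa^2U(\nu\kappa^3t,\kappa(x-t))$. With a forcing term $G$, the system becomes
$$U_t=\mathcal AU-\partial M^{-1}N(U)+G,\qquad M=1-\kappa^2\partial^2,\quad N(U)=(4\eta u,\,2u^2), \tag{2.1}$$
$$\mathcal AU=-\frac{\partial}{\nu\kappa^2}\Big(M^{-1}(1-\alpha\kappa^2\partial^2)u-\eta,\ M^{-1}(1-\gamma\kappa^2\partial^2)\eta-u\Big).$$
A rescaled speed $\omega$ corresponds to $c=1+\nu\kappa^2\omega$. Put $r=\frac12(\eta+u)$ and $l=\frac12(\eta-u)$. Up to forcing,
$$r_t+\partial M^{-1}\big(r_{xx}+\tfrac{\alpha-\gamma}{2\nu}l_{xx}+2\eta u+u^2\big)=0,\qquad 2\eta u+u^2\ge2r^2-2l^2. \tag{2.2}$$
For $\kappa=0$ and $l=0$ this is KdV, $r_t+r_{xxx}+6rr_x=0$. Its solitons are $Q_\omega=\frac\omega2\operatorname{sech}^2(\frac{\sqrt\omega}2x)$.

### Solitary waves

**Lemma 2.1.** There are $c_*>1$, even solitary waves $\Phi_c$ for $1<c<c_*$, and numbers $\mu(c)>0$ with $\nu\mu(c)^2/(c-1)\to1$ as $c\to1$, such that the following holds. Let $\mathbf Q_\omega$ be the rescaled profile and $\mu=\mu(c)/\kappa$. As $\kappa\to0$, locally uniformly in $\omega>0$:

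1. $\mathbf Q_\omega\to(Q_\omega,Q_\omega)$ and $\partial_\omega\mathbf Q_\omega\to\partial_\omega(Q_\omega,Q_\omega)$, with all $x$-derivatives, in the norm $\sup e^{0.9\sqrt\omega|x|}|\cdot|$.
2. $|\partial^j\mathbf Q_\omega|\lesssim_j e^{-\mu|x|}$. Also $e^{-\mu x}\mathbf Q_\omega'(x)\to C_\omega(1,1)$, with $C_\omega>0$, as $(x,\kappa)\to(-\infty,0)$.

*Proof.* With $s=\kappa^2\xi^2$, the profile equation is
$$\begin{pmatrix}c(1+s)&-(1+\alpha s)\\-(1+\gamma s)&c(1+s)\end{pmatrix}\widehat{\mathbf Q}=\nu\kappa^2\widehat{N(\mathbf Q)} .$$
The determinant is $(c^2-\alpha\gamma)(s+s_1)(s+s_2)$. The $s_i$ are analytic in $c$, with $s_1\sim(c-1)/\nu$ and $s_2\to2\nu/(1-\alpha\gamma)$ as $c\to1$. Put $\mu(c)=\sqrt{s_1}$. Partial fractions give
$$\mathbf Q=R_1(\mu^2-\partial^2)^{-1}N(\mathbf Q)+R_2(s_2\kappa^{-2}-\partial^2)^{-1}N(\mathbf Q).$$
The matrices $R_i$ are analytic in $c$, and at $c=1$ we have $R_1=\mathbf P:=\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$.

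On exponentially weighted spaces of even functions, this equation is $C^1$ in $(\mathbf Q,\omega)$, continuously down to $\kappa=0$. At $\kappa=0$ it is solved by $(Q_\omega,Q_\omega)$. The linearization there is the identity plus a compact operator. It is injective because $\omega-\partial^2-6Q_\omega$ has no even kernel.

The implicit function theorem gives (1). Its uniqueness statement shows that the profiles are rescalings of one family $\Phi_c$. Finally $N(\mathbf Q)$ and its derivatives are $O(e^{-1.8\sqrt\omega|x|})$. The explicit kernels then give (2), with $C_\omega=\frac32\int e^{-\sqrt\omega x}Q_\omega^2$. ∎

We take $c_*$ so close to $1$ that $\nu\mu(c)^2\le1.1(c-1)$. The symmetry $(\eta,u)(t,x)\mapsto(\eta,-u)(t,-x)$ defines $\Phi_{-c}$.

### Approximate solutions

We need a class of solutions that is closed under subtracting a solitary wave. Write $|G|_2=|G|+|G_x|+|G_{xx}|$.

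In the original variables, an *approximate solution of size $\varepsilon$* is a function $U\in C([T,\infty);H^1)$ with $\|U(t)\|_{H^1}\le\varepsilon$ that solves (1.1) with a term $G\in C([T,\infty);H^2)$ added to $U_t$. We require $\|G(t)\|_{H^2}\to0$ and
$$\varrho U\in L^2_{t,x},\qquad \varrho^{-1}|G|_2\in L^2_{t,x},\qquad \varrho=\sum_{j=1}^J\varrho_j,\quad\varrho_j=e^{-\frac12\mu(c_j(t))|x-x_j(t)|}.$$
Here $c_j(t)$ and $x_j'(t)$ have a common limit in $(1,c_*)$. Exact solutions are the case $J=0$, $G=0$.

We say that $U$ *sheds a wave of speed $c$* if there are $C^1$ functions $c(t)\to c$ and $x(t)$, with $x'(t)\to c$, such that:

- $V=U-\Phi_{c(t)}(\cdot-x(t))$ is, for large $t$, an approximate solution of size $\varepsilon$, with the same weights and one more centred at $x(t)$;
- $V(t,x(t)+\cdot)\to0$ in $H^1_{loc}$, and $|x(t)-x_j(t)|\to\infty$ for all $j$.

The local convergence implies
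$$\limsup_{t\to\infty}\|V\|_{H^1}^2=\limsup_{t\to\infty}\|U\|_{H^1}^2-\|\Phi_c\|_{H^1}^2. \tag{2.3}$$

The letter $g$ denotes errors caused by $G$ on a time interval $[t_0,t_1]$. For fixed $U$ and $\kappa$, they tend to zero as $t_0\to\infty$, uniformly in all other choices. Examples are $\sup_t\|G\|_{H^2}$, $\|G\|_{L^2H^2}$ and $\iint|G|_2|U|$. For exact solutions $g=0$.

## 3. Energy estimates and KdV limits

We use the rescaled variables, with $\kappa,\varepsilon,g$ small. Then $\kappa^2\|U\|_\infty\lesssim\varepsilon$. Define
$$e(U)=\tfrac12\big(|U|^2+\kappa^2\gamma\eta_x^2+\kappa^2\alpha u_x^2\big)+2\nu\kappa^2\eta u^2,\qquad D(U)=|U_x|^2+\kappa^{-2}l^2 .$$
The density $e$ equals its quadratic part up to a factor $1+O(\varepsilon)$. Also $e\lesssim r^2+\kappa^2D$ and $\int e\lesssim\varepsilon^2\kappa^{-3}$. We write $c_0$ for small positive constants.

**Lemma 3.1.** Up to forcing, $e_t+J_x=0$. For bounded $\rho>0$ with $|\rho'|\le b\rho$ and $b\le3$,
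$$\int\rho J\le-c_0\int\rho D+Cb^2\int\rho|U|^2+C\int\rho|U|^3. \tag{3.1}$$

*Proof.* We use the original variables, so that $M=1-\partial^2$ and $b$ is replaced by the small number $b'=\kappa b$. Let $F_1=M^{-1}(u-\alpha u_{xx}+\eta u)$ and $F_2=M^{-1}(\eta-\gamma\eta_{xx}+\frac12u^2)$. The energy density $h=\frac12(|U|^2+\gamma\eta_x^2+\alpha u_x^2+\eta u^2)$ satisfies $h_t+j_x=0$, where
$$j=F_1F_2-F_{1,x}F_{2,x}+\alpha u_xF_{2,x}+\gamma\eta_xF_{1,x}.$$
This is a direct computation for smooth solutions, and it extends to $H^1$ by density. The flux $J$ is the rescaling of $(j-h)/(\nu\kappa^2)$.

Put $s=(1+\xi^2)^{-1}$, $P=s(1+\alpha\xi^2)$, $R=s(1+\gamma\xi^2)$ and $\Omega=\xi\sqrt{PR}$. Then
$$\sqrt{PR}\,\Omega'=PR-s(P+R-2PR).$$
For $\xi\ne0$ we have $P+R<2$ and $P,R>s$. Hence $0<s(P+R-2PR)<2PR$, and so $|\Omega'|<\sqrt{PR}<1$. Moreover $PR\to\alpha\gamma<1$ at infinity, and $\Omega=\xi-\nu\xi^3+O(\xi^5)$ at zero. In particular
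$$1-\Omega'\gtrsim\xi^2/(1+\xi^2),\qquad1+\Omega'\gtrsim1. \tag{3.2}$$
The quadratic part of $\int(h-j)$ has symbol
$$\tfrac12(1+\gamma\xi^2)|\hat\eta|^2+\tfrac12(1+\alpha\xi^2)|\hat u|^2-\Omega'\sqrt{(1+\alpha\xi^2)(1+\gamma\xi^2)}\operatorname{Re}\hat\eta\bar{\hat u}.$$
Near $\xi=0$ this equals $2|\hat l|^2+3\nu\xi^2|\hat r|^2+O(\xi^2|\hat l||\hat U|+\xi^4|\hat U|^2)$. Together with $|\Omega'|<1$, this shows that the symbol is $\gtrsim|\hat l|^2+\xi^2|\hat U|^2$ for all $\xi$.

Pointwise, the quadratic part of $h-j$ is $2l^2+B+\partial_x\tilde B$. Here $B$ is a quadratic form in $U_x$, $M^{-1}U_x$ and $\partial M^{-1}U_x$, and $\tilde B$ is bilinear in $U$ and $M^{-1}U_x$.

Apply the unweighted bound to $\zeta U$, where $\zeta=\sqrt\rho$. The kernels of $M^{-1}$ and $\partial M^{-1}$ decay exponentially. So commuting $\zeta$ through the operators, and integrating $\partial_x\tilde B$ by parts, costs
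$$O\big(b'\|\zeta U\|_2\|\zeta U_x\|_2+b'^2\|\zeta U\|_2^2+b'\|\zeta U_x\|_2^2\big).$$
The terms of higher degree are $O(\int\rho|U|^3+\|U\|_\infty\int\rho|U_x|^2)$. Absorb the small terms and rescale. ∎

Let $\varphi_b(x)=(1+e^{-bx})^{-1}$. Tile the line by unit intervals with centres $z_j$ and energies $m_j$. On each of them the Sobolev inequality gives $\int|U|^3\le\epsilon\int|U_x|^2+C_\epsilon(m_j^{3/2}+m_j^{5/3})$. With all weights centred at a path $y(t)$, we obtain
$$\frac d{dt}\int\varphi_be+c_0\int\varphi_b'D\le-\dot y\int\varphi_b'e+C\sum_j\varphi_b'(z_j-y)\,m_j\big(b^2+m_j^{1/2}+m_j^{2/3}\big)+C\int|G|_2|U|. \tag{3.3}$$
Fix $C_2\ge10$ such that the terms of the sum with $m_j\le m\le1$ contribute at most $\frac12C_2(b^2+m^{1/2})\int\varphi_b'e$.

Fix a small $a>0$. Everything below holds for every sufficiently small $a$, and constants may depend on it. Put
$$v_0=10C_2a^2,\qquad\varphi=\varphi_a,\qquad\mathcal E(t,y)=\int\varphi(x-y)\,e(t,x)\,dx .$$

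**Lemma 3.2 (control behind the front).** Suppose $\int_{x>0}e\le1$ on an open time interval $I$. Let $I'\subset I$ be compact and $0<b\le1$. If $\kappa,\varepsilon$ are small depending on $I,I',b$, then
$$\sup_{I'}\int\varphi_be+\int_{I'}\!\int e^{-b|x|}D\le C(I,I',b).$$

The total energy does not enter this bound.

*Proof.* Let $\rho=\operatorname{sech}b(x-1)$, so that $\rho'\gtrsim\rho$ on $x\le0$. Let $\vartheta(t)$ be a cutoff in $I$, and put $\Lambda=\iint\vartheta^4\rho e$. Test (2.2) with $\vartheta^4\rho$. Since $M^{-1}\rho'=\rho'+O(\kappa^2\rho)$, we get
$$\iint\vartheta^4\rho r^2\lesssim1+\Lambda^{1/2}+\kappa^2\Lambda+\iint\vartheta^4\rho l^2 .$$
Next test the energy law with $\kappa^2\vartheta^4\varphi_b$ and use (3.1). We have $\kappa^2|U|\lesssim\varepsilon$, $\kappa^2\vartheta^3\le\kappa\vartheta^4+\kappa^5$ and $\int e\lesssim\kappa^{-3}$. Hence
$$\kappa^2\iint\vartheta^4\rho D\lesssim1+(\kappa+\varepsilon)\Lambda .$$
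Since $l^2\le\kappa^2D$ and $e\lesssim r^2+\kappa^2D$, the two bounds give $\Lambda\lesssim1$.

By (3.3), $X=1+\int\varphi_be$ satisfies, up to forcing,
$$X'+c_0\int\varphi_b'D\lesssim X\Big(1+\int e^{-b|x|/3}e\Big).$$
The bound on $\Lambda$ provides a time before $I'$ at which $X\lesssim1$. The same bound with $b/3$ controls the time integral of the bracket. Gronwall's inequality finishes the proof. ∎

**Lemma 3.3 (tails).** Let $\ell,\tilde\ell$ be affine functions of $t$. Suppose $\int_{x>\ell(t)}e\le m\le1$ on $[t_1-\tau,t_2+\tau]$, and $\tilde\ell'\ge C_2(a^2+m^{1/2})$. Then
$$\mathcal E(t_2,\tilde\ell(t_2))\le\mathcal E(t_1,\tilde\ell(t_1))+C\int_{t_1}^{t_2}e^{-a(\tilde\ell-\ell)}dt+g .$$
The constant depends only on $a$, $\tau$ and a bound for $|\ell'|$.

*Proof.* Use (3.3) with $y=\tilde\ell$, starting the tiling at $\ell(t)$. The intervals to the right of $\ell$ are absorbed by the transport term. By Lemma 3.2, the $j$-th interval to the left has energy $\lesssim e^{aj/2}$. Its weight is $\lesssim e^{-aj}e^{-a(\tilde\ell-\ell)}$. Sum over $j$. ∎

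A *KdV solution* on $I$ will mean a distributional solution $r\in C(I;L^2_{loc})\cap L^2_{loc}(I;H^1_{loc})$ for which $\int_{x>0}r^2$ is locally bounded in time. We write $\mathcal E[r](t,y)=\int\varphi(x-y)r^2$.

**Lemma 3.4 (limits).** Let $U_n$ be rescaled approximate solutions with $\kappa_n,\varepsilon_n,g_n\to0$. Suppose that for each compact subinterval of an open interval $I$ there is $X$ such that $\int_{x>X}e_n\le1$ on it for large $n$. Then the following hold along a subsequence.

(a) $r_n(t)\rightharpoonup r(t)$ in $L^2_{loc}$, locally uniformly in $t$. The limit is a KdV solution, with $e^{-b|x|}r\in L^\infty_{loc}L^2$ and $e^{-b|x|}r_x\in L^2_{loc}L^2$ for all $b>0$. At almost every time, called *good*, $\int e^{-b|x|}e(U_n-(r,r))\to0$ for all $b>0$.

(b) $\mathcal E_n$ converges pointwise to a function $\bar{\mathcal E}$. On compact line segments and rectangles, $\limsup\sup\mathcal E_n\le\sup\bar{\mathcal E}$ and $\liminf\inf\mathcal E_n\ge\inf\bar{\mathcal E}$. The *energy at infinity* $A(t)=\bar{\mathcal E}(t,+\infty)$ satisfies $\lim_{y\to\infty}\sup_{s\le t\le s'}\bar{\mathcal E}(t,y)=A(s)$. In particular $A$ is nonincreasing.

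(c) For $s<t$,
$$\mathcal E[r](t,y)+A(t)\le\bar{\mathcal E}(t,y)\le\mathcal E[r](t,y)+A(s).$$
At good times the first inequality is an equality.

(d) Let $\ell$ be a line of slope $v$, and centre the weights at $\ell$. For $s<t$,
$$\bar{\mathcal E}(t,\ell(t))-\bar{\mathcal E}(s,\ell(s))\le\int_s^t\!\!\int\big[\varphi'(4r^3-3r_x^2-vr^2)+\varphi'''r^2\big].$$

*Proof.* (a) By Lemma 3.2, $l_n$ and $\kappa_n\partial_xU_n$ tend to zero in weighted $L^2_{t,x}$. By (2.2) and the Aubin–Lions lemma, $r_n$ converges weakly as stated, and strongly in weighted $L^2_{t,x}$. So $r$ solves KdV. Since $r^2$ and $r_x$ lie in $L^2_{loc}$, mollification gives the local conservation law for $r^2$. This gives continuity in $L^2_{loc}$.

(b) By (3.3) and Lemma 3.2, locally uniformly,
$$\mathcal E_n(t,y)\le\mathcal E_n(s,y)+C(t-s)+o(1)\qquad(s<t). \tag{3.4}$$
Also $|\partial_y\mathcal E_n|\le a\mathcal E_n$. Helly's theorem gives convergence, and fine partitions give the bounds on $\sup$ and $\inf$. The statement about $A$ follows from Lemma 3.3 with $m=1$ and $\ell$ constant.

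(c) For $X>y$, weak lower semicontinuity gives
$$\bar{\mathcal E}(t,y)-\bar{\mathcal E}(t,X)\ge\int(\varphi(x-y)-\varphi(x-X))r^2,$$
with equality at good times. Letting $X\to\infty$ gives the first inequality. For the second, use the equality at good times increasing to $t$, together with (3.4) and (b).

(d) The cubic terms of $\iint\varphi'J_n$ without derivatives converge, since $U_n$ converges in weighted $L^3_{t,x}$. The other terms of degree at least three are $O(\varepsilon_n)$.

In the quadratic part write $U_n=(r,r)+Z_n$. Then $Z_n\to0$ strongly in weighted $L^2_{t,x}$ and weakly in weighted $L^2H^1$. The cross terms tend to zero, because $M^{-1}\to1$ and $\kappa\partial M^{-1}\to0$ strongly. By the proof of Lemma 3.1, the part quadratic in $Z_n$ is at most $o(1)$. Finally, on $(r,r)$ the flux tends to $(r^2)_{xx}-3r_x^2+4r^3$. ∎

## 4. KdV solutions with no condition at $-\infty$

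Let $r$ be a KdV solution and $L(t)=-\partial^2-r(t)$. Inequalities for $L$ are meant as quadratic forms on $C_c^\infty$.

**Lemma 4.1.** For $E\in\mathbb C$ the Lax system
$$L\psi=E\psi,\qquad\psi_t=(4E-2r)\psi_x+r_x\psi$$
has a two-dimensional space of solutions with $\psi,\psi_x$ continuous. The transfer matrices for $(\psi,\psi_x)$ have determinant one, are entire in $E$, and are real for real $E$.

On a rectangle they are bounded in terms of its size, $|E|$, and the $L^\infty_tL^2_x$ norm of $r$ there. They converge to the free ones when this norm tends to zero.

For nonreal $E$, the function $W=-\operatorname{Im}(\bar\psi\psi_x)/\operatorname{Im}E$ satisfies
$$W_x=|\psi|^2,\qquad W_t+W_{xxx}-6(\operatorname{Re}E)W_x=6|\psi_x|^2. \tag{4.1}$$

*Proof.* For smooth $r$, (4.1) is a direct computation. The $x$-derivative of its second equation is a conservation law for $|\psi|^2$, valid for all $E$.

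On a bounded interval, the ODE bounds the $H^2$ norm of $\psi$ by $(\int\chi|\psi|^2)^{1/2}$, where $\chi\ge0$ is a fixed bump function. The constant depends only on $|E|$ and the local $L^2$ norm of $r$. So the conservation law gives a Gronwall bound for $\int\chi|\psi|^2$.

In general, mollify $r$ in $x$. The mollified function solves KdV with a residual $f$ that tends to zero in $L^1_{t,x,loc}$, because $rr_x\in L^1_{loc}$. Solve the time equation on one line $x=x_0$, and then solve the space equation. The defect in the time equation solves the spatial ODE with source $\pm f\psi$ and zero data at $x_0$. It is therefore $O(\|f(t)\|_{L^1_{loc}}\|\psi(t)\|_{L^2_{loc}})$, and the Gronwall bound persists.

The theorems of Arzelà–Ascoli and Montel give a limit with the stated properties. The same compactness gives the convergence to the free matrices, if we write $\psi_t=(4E-3r)\psi_x+(r\psi)_x$. ∎

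**Lemma 4.2.** If $W(t_0,\cdot)\ge0$, then $W(t_1,\cdot)\ge0$ for all $t_1>t_0$.

*Proof.* Remove the drift in (4.1) by a change of frame. Suppose $W(t_1,X)<0$. Since $W$ increases in $x$, there is a constant $C_0$ with $V=C_0-W\ge1$ on $[t_0,t_1]\times(-\infty,X]$. Put $n=|\psi|^2$, $h=\log V$ and $p=-h_x=n/V\ge0$. Then
$$h_t=(n_{xx}-6|\psi_x|^2)/V,\qquad n_x/V=p_x-p^2,\qquad n_{xx}/V=p_{xx}-3pp_x+p^3 .$$
From $|n_x|\le2|\psi||\psi_x|$ we get $6|\psi_x|^2/V\ge-3pn_x/V-\frac32p^3$. Therefore
$$h_t\le p_{xx}-\tfrac12p^3 .$$
Let $\chi$ be the sixth power of a standard cutoff that is supported in $[-2R,X]$ and equals $1$ on $[-R,X-1]$. Young's inequality gives
$$\frac d{dt}\int\chi h\lesssim\int|\chi''|^{3/2}\chi^{-1/2}\lesssim1$$
uniformly in $R$. But $h(t_1)-h(t_0)$ is bounded below by a positive constant on $x\le X$. Letting $R\to\infty$ gives a contradiction. ∎

### A dichotomy along a line

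Write $E=-k^2$ with $\operatorname{Re}k>0$, and call $\psi_x/\psi$ the *slope* of $\psi$. Suppose $\int_{x>vt}r^2\to0$ as $t\to\pm\infty$, for one choice of sign and some $v\ge0$. Follow solutions at integer times along the line $x=vt+v+1$.

By Lemma 4.1 the one-step transfer matrices converge to the free one. Its eigenvectors $e^{k(x-4k^2t)}$ and $e^{-k(x-4k^2t)}$ have slopes $k$ and $-k$. The slope $-k$ is dominant when
$$\pm\operatorname{Re}\,k(4k^2-v)>0. \tag{4.2}$$
Under (4.2), the Poincaré–Perron theorem gives exactly one solution $\psi^*$, up to scalars, whose slope tends to $k$. All other slopes tend to $-k$. Indeed, the inverse Möbius maps eventually contract a fixed disc around $k$, and $\psi^*$ is the limit of their compositions. This also shows that $\psi^*$ is locally holomorphic in $k$ and real for real $k$.

We record three consequences.

**(i)** If $k$ is nonreal and $W\ge0$ along the line, then $\psi=\psi^*$. The reason is that $W\ge0$ means $\operatorname{Im}(\text{slope})\cdot\operatorname{Im}k\ge0$, so the slope cannot tend to $-k$.

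**(ii)** The solution $\psi_+$ that is $L^2$ at $+\infty$ at one time is so at all times, because the bounds of Lemma 4.1 are uniform as $x\to+\infty$. Its slope tends to $-k$, since $r$ becomes small in $L^2$ to the right of the line. So $\psi_+$ and $\psi^*$ are independent.

**(iii)** Let $k_0>0$ satisfy (4.2). Take a self-adjoint realization of $L(t)$, and let $\psi_-$ be its Weyl solution at $-\infty$. If $\psi_-=\psi^*$ for nonreal $k$ near $k_0$, then $-k_0^2$ is not in the spectrum.

To see (iii), note that $\psi_+$ is holomorphic near $k_0$, since the essential spectrum on the right half-line is $[0,\infty)$. By (ii), the Green function extends holomorphically across the real axis and is real there. Now apply Stone's formula.

**Proposition 4.3.** If $v>0$ and $\int_{x>vt}r^2\to0$ as $t\to+\infty$, then $L(t)\ge-v/4$ for all $t$.

*Proof.* Take any self-adjoint realization of $L(t)$. For nonreal $k$, its Weyl solution $\psi_-$ has $W=\int_{-\infty}^x|\psi_-|^2\ge0$. Lemma 4.2 and (i) give $\psi_-=\psi^*$ near each $k_0>\sqrt v/2$. Apply (iii). ∎

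**Proposition 4.4 (rigidity).** Let $r$ be a KdV solution defined for all $t\le0$, and let $K,b>0$. Assume:

- $L(t)\ge-K^2$ for $t\le0$;
- $\int_{x>vt}r^2\to0$ as $t\to-\infty$, for every $v<4K^2$;
- $\int_0^\infty e^{bx}|r|\,dx$ is finite for $t\le0$ and tends to zero as $t\to-\infty$.

Then for each $t\le0$, $r(t)$ is zero or a translate of $Q_{4K^2}$.

*Proof.* Fix $t$. Being semibounded, $L(t)$ is limit point at both ends. For nonreal $k$, take solutions with $W\ge0$ at times tending to $-\infty$. By Lemma 4.2, a normalized limit of them has $W\ge0$ at all times. It is $L^2$ at $-\infty$, so it is $\psi_-$.

By (i) and (iii), there is no spectrum in $(-v/4,0)$ for any $v<4K^2$. Hence the spectrum lies in $\{-K^2\}\cup[0,\infty)$.

The Jost solution $f(x,k)\sim e^{-kx}$ is holomorphic for $\operatorname{Re}k>-b/2$. For $\operatorname{Re}k>0$ the Lax flow preserves its span, by (ii). By analyticity this holds in the whole half-plane.

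Take $0<\operatorname{Re}k<b/2$ with $\operatorname{Re}k^3<0$. Then (4.2) holds with $v=0$ and $t\to-\infty$. The slope of $f(\cdot,-k)$ at $x=1$ tends to $k$. Thus $f(\cdot,-k)=\psi^*=\psi_-$ up to scalars, and the diagonal Green function $\Gamma$ satisfies
$$2k\Gamma(x,k)=f(x,k)f(x,-k).$$
The right side is even in $k$, holomorphic for $|\operatorname{Re}k|<b/2$, and equal to $1+O(1/|k|)$ for $|\operatorname{Re}k|\le b/4$. The left side is holomorphic for $\operatorname{Re}k>0$, apart from a possible simple pole at $K$. By its Herglotz representation, it grows at most polynomially in $\operatorname{Re}k\ge b/4$. Liouville's theorem gives
$$2k\Gamma=1+\frac{h(x)}{k^2-K^2},\qquad h(+\infty)=0 .$$
As a product of two solutions, $\Gamma$ satisfies $\Gamma'''=4(k^2-r)\Gamma'-2r'\Gamma$. Comparing powers of $k$ gives $h=r/2$ and $r'''+6rr'=4K^2r'$. The only solutions on all of $\mathbb R$ that vanish at $+\infty$ are zero and the translates of $Q_{4K^2}$. ∎

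**Lemma 4.5.** Let $e^{-b|x|}r\in H^1$ for all $b>0$, and suppose $-\partial^2-r\ge-v_0$. If $a$ is small, then
$$\int\big[\varphi'(4r^3-3r_x^2-\tfrac14r^2)+\varphi'''r^2\big]\le0 .$$

*Proof.* The constants in this proof do not depend on $a$. There is a positive solution of $(L+v_0)\psi=0$. Its logarithmic derivative $w$ gives the Miura representation $p:=v_0-r=w'+w^2$. This Riccati equation implies $|w(x)|\lesssim1+\int_{x-1}^{x+1}|p|$, which justifies the integrations by parts below. We have
$$p'^2+2p^3=w''^2+10w^2w'^2+2w^6+\big(2ww'^2+\tfrac65w^5\big)' .$$
Let $0\le\rho\le\varphi'$ and $|\rho'|\le3a\rho$. Integration by parts gives
$$\int\rho(p'^2+2p^3)\ge-Ca^2\int\rho(w'^2+w^4),\qquad\int\rho(w'^2+w^4)\lesssim\int\rho(p^2+a^4).$$
Hence
$$4\int\rho r^3\le2\int\rho r_x^2+Cv_0\int\rho(r^2+v_0^2).$$

Let $\mathcal B=\{|r|\ge1/32\}$ and take $\rho=\varphi'e^{-2a\operatorname{dist}(x,\mathcal B)}$. Then $4\int(\varphi'-\rho)|r|^3\le\frac18\int\varphi'r^2$. Each unit interval that meets $\mathcal B$ has $\int(r^2+r_x^2)\gtrsim1$. Therefore $\int\rho\lesssim a^{-1}\int\varphi'(r^2+r_x^2)$.

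Since $v_0$ and $v_0^3/a$ are small and $|\varphi'''|\le a^2\varphi'$, the claim follows. ∎

## 5. A leading wave is not slowed down from behind

Fix $\omega_*\in[v_0,4]$. Put $\beta=0.57\sqrt{\omega_*}$ and $\|f\|_\beta=\|e^{\beta z}f\|_2$. Let $\sigma$ exchange the two components of a vector, and put $\Pi(U,V)=\int MU\cdot\sigma V$. Fix an odd $\chi\in C_c^\infty$ with $z\chi\ge0$ and $\chi\not\equiv0$.

With $z=x-y(t)$, consider decompositions $U=\mathbf Q_{\omega(t)}(z)+V(t,z)$ such that
$$\Pi(\mathbf Q_\omega,V)=\int\chi\,r_V=0,\qquad|\omega-\omega_*|\le\delta,\qquad\int\varphi\,e(V)\le\delta^2. \tag{5.1}$$
Here $r_V$ is the $r$-component of $V$. The remainder may be very large far behind the wave.

We have $\Pi(\mathbf Q,\partial_\omega\mathbf Q)\approx1$ and $\int\chi Q'\ne0$, and the cross terms vanish by parity. So the implicit function theorem provides $C^1$ parameters $\omega,y$, and continues them as long as the two inequalities in (5.1) are strict.

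Put $\rho=\operatorname{sech}(\mu z)$, where $\mu$ is the exact decay rate of $\mathbf Q_{\omega(t)}$, and let $Y=\int\rho\,e(V)\lesssim\delta^2$. For small $\delta$ and $\kappa$ we have $\frac12(\mu+a)\le\beta\le\mu-a$.

**Proposition 5.1.** Let $\delta,\kappa,\varepsilon,g$ be small, and let (5.1) hold on $[t_0,t_1]$. Put
$$E_0=\int\varphi\,e(V(t_0)),\qquad\mathcal R=\int e^{-a|z|}e(V(t_0))+\kappa^2E_0+g .$$
Then $V=V_1+V_2$, and with $E_1(t)=\int\varphi\,e(V_1(t))$ we have
$$E_1(t)\le E_0+C\mathcal R,\qquad\int e^{2\beta z}e(V_2(t))\le C, \tag{5.2}$$
$$c_0\int_{t_0}^tY\le\omega(t)-\omega(t_0)+C_1\big(E_0-E_1(t)\big)+C\mathcal R. \tag{5.3}$$
The constants depend only on $a,\alpha,\gamma$. If $t_1=\infty$, then $U$ sheds a wave of rescaled speed $\lim\omega(t)$.

*Proof.*

**Step 1: the forcing.** We claim that $\|\varrho\rho\|_{L^2_{t,x}}$ is bounded in terms of $U$ and $\kappa$ alone. Let $\omega_j$ be the limiting rescaled speed of the $j$-th weight.

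If $\omega_j\ge2\omega_*$, then $\dot x_j-\dot y\ge\omega_*/2$ at late times, by (5.5) below. Also $\|\varrho_j\rho\|_2\lesssim e^{-c_0|x_j-y|}$, which is then square integrable in time.

If $\omega_j<2\omega_*$, the exponent of $\varrho_j$ is at most $0.75\sqrt{\omega_*}<\mu$. Then $\|\varrho_j\rho\|_2\lesssim\varrho_j(t,y)\lesssim\|\varrho_jU\|_2$, because $U$ is close to $\mathbf Q$ on $|z|<1$.

This proves the claim. Consequently $\iint|G|_2(\rho+|V|)\le g$.

**Step 2: modulation.** Let $N(\cdot,\cdot)$ be the symmetric bilinear form of $N$. Then
$$V_t=(\mathcal A+\dot y\partial)V-\partial M^{-1}N(V)+G+G^\sharp,$$
$$G^\sharp=-2\partial M^{-1}N(\mathbf Q,V)+(\dot y-\omega)\mathbf Q'-\dot\omega\,\partial_\omega\mathbf Q .$$
The system is Hamiltonian. So its linearization in the frame of $\mathbf Q$ has the form $\partial M^{-1}\sigma\mathcal L$, with $\mathcal L$ symmetric and $\mathcal L\mathbf Q'=0$. It is therefore annihilated by $\Pi(\mathbf Q,\cdot)$. Differentiating the first orthogonality condition gives
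$$\dot\omega\big[\Pi(\mathbf Q,\partial_\omega\mathbf Q)-\Pi(\partial_\omega\mathbf Q,V)\big]=\int\mathbf Q'\cdot\sigma N(V)-(\dot y-\omega)\Pi(\mathbf Q',V)+\Pi(\mathbf Q,G). \tag{5.4}$$
The bracket is positive and $\approx1$. The second condition involves only the $r$-equation (2.2), which contains no negative power of $\kappa$. Hence
$$|\dot y-\omega|\lesssim Y^{1/2}+\|G\|_2,\qquad|\dot\omega|\lesssim Y+\|G\|_2^2+\int\rho|G|. \tag{5.5}$$

**Step 3: the sign of the force.** Write $V=(\eta,u)$ in this step. The first term on the right of (5.4) is $\int(2\mathbf Q_\eta'u^2+4\mathbf Q_u'\eta u)$. By Lemma 2.1(2) and the inequality in (2.2), there is a fixed $z_0$ such that
$$\int\mathbf Q'\cdot\sigma N(V)\ge c_0Y-C\kappa^2\int\rho D(V)-C\int_{z>-z_0}\rho|V|^2. \tag{5.6}$$

To bound the middle term, apply the energy law and (3.1) to $V$ with the weight $\kappa^2\varphi_\mu(z)$. The time dependence of $\mu$ contributes $O(\kappa^2\delta^2|\dot\omega|)$. The forcing $G^\sharp$ is controlled by
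$$\big\|\rho^{-1/2}(|G^\sharp|+\kappa|G^\sharp_z|)\big\|_2\lesssim\kappa^{-1}Y^{1/2}+\|G\|_2 .$$
Using also (5.5) and Step 1, we get
$$\kappa^2\iint\rho D(V)\lesssim\kappa^2E_0+(\kappa+\varepsilon)\int Y+g. \tag{5.7}$$

**Step 4: the incoming radiation.** Let $\chi_+$ be a smooth cutoff, equal to $0$ for $z\le0$ and to $1$ for $z\ge1$. Let $V_1$ solve (2.1) with data $\chi_+V(t_0)$ and forcing $\chi_+G$, written in the variable $z$. Put $V_2=V-V_1$.

The function $V_2$ solves a linear equation with bounded coefficients, whose data and sources have finite norm $\|\cdot\|_\beta$. So $\|V_2\|_\beta$ is finite. We make the bootstrap assumption $\int\|V_2\|_\beta^2dt\le1$.

By Step 1, $\iint|\chi_+G|_2|V_1|\le g$. Hence $\int e(V_1)\lesssim\delta^2+g$. Since $\dot y\ge v_0/2$, (3.3) gives
$$E_1(t)+c_0I_1(t)\le E_0+C\mathcal R,\qquad I_1(t):=\int_{t_0}^t\!\!\int e^{-a|z|}|V_1|^2. \tag{5.8}$$

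**Step 5: the weighted part.** Let $S(t,s)$ be the propagator of $\mathcal A+\dot y\partial$. On the weighted space it is a Fourier multiplier, evaluated at $\zeta=\xi+i\beta$. The symbol of $\mathcal A$ has uniformly bounded eigenprojections, and its eigenvalues are
$$\lambda_\pm=\frac i{\nu\kappa^3}\big(\kappa\zeta\mp\Omega(\kappa\zeta)\big).$$
Put $m^2=\xi^2/(1+\kappa^2\xi^2)$. Taylor expansion to third order in $i\kappa\beta$, together with (3.2), gives
$$\operatorname{Re}\lambda_+\le\beta^3-c_0m^2+O(\kappa),\qquad\operatorname{Re}\lambda_-\le-c_0\kappa^{-2}.$$
Translation adds $-\beta\dot y$ to the real parts. So, with $\tau=t-s$, the symbol of $S$ is $O(e^{-c_0\tau(1+m^2)})$.

The symbol of $\partial M^{-1}$ is $O(\langle\xi\rangle/(1+\kappa^2\xi^2))$. Treating $|\xi|\le1/\kappa$ and $|\xi|>1/\kappa$ separately, we obtain the following bounds on the spaces with weight $e^{\beta z}$:
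$$\|S\partial M^{-1}\|_{L^2\to L^2}+\|S\partial M^{-1}\|_{L^1\to L^2}+\kappa^{1/2}\|\partial S\partial M^{-1}\|_{L^2\to L^2}\lesssim\tau^{-3/4}e^{-c_0\tau}. \tag{5.9}$$

Let $S_0(\tau)=e^{\tau(\omega_*\partial-\partial^3)}$, and let $o(1)$ refer to $\delta,\kappa,g\to0$. For fixed $\tau$, the symbols of $S$ and $S\partial M^{-1}$ converge uniformly to those of $S_0\mathbf P$ and $S_0\mathbf P\partial$. Indeed, they converge locally in $\xi$ and are uniformly small for large $\xi$. By dominated convergence, the operator norms of the differences are bounded by a function of $\tau$ whose $L^1$ norm is $o(1)$.

The nonlinear source satisfies
$$\big\|e^{\beta z}(N(V)-N(V_1))\big\|_1\le o(1)\big(\|V_2\|_\beta+Y^{1/2}+\|e^{-a|z|/2}V_1\|_2\big). \tag{5.10}$$
On $z>0$ this follows by factoring out $V_2$. On $z<0$ it follows from $\beta\ge\frac12(\mu+a)$.

Let $Q=Q_{\omega_*}$ and $V_2=(\eta_2,u_2)$. Define $w$ by $w(t_0)=0$ and
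$$w_t=\omega_*w_z-w_{zzz}-\partial\big(Q(2\eta_2+4u_2)\big)+(\dot y-\omega)Q'-\dot\omega\,\partial_\omega Q .$$
Compare the Duhamel formulas for $V_2$ and $w$, and use Young's inequality in time. This gives $V_2=(w,w)+h$ with
$$\int\|h\|_\beta^2\lesssim\mathcal R+I_1+o(1)\int\big(\|V_2\|_\beta^2+Y\big).$$

We now use the following result.

> **Theorem (Pego–Weinstein [PW, Theorems 3.1 and 4.2]).** Let $0<\beta<\sqrt{\omega_*/3}$ and $A_0=\omega_*\partial-\partial^3-6\partial(Q\,\cdot)$. In the norm $\|\cdot\|_\beta$, zero is an isolated eigenvalue of $A_0$, with generalized kernel spanned by $Q'$ and $\partial_\omega Q$. On the complementary spectral subspace, $\|e^{tA_0}\|\le Ce^{-c_0t}$.

Duhamel's formula from $S_0$ also gives $\|e^{tA_0}\partial\|\lesssim t^{-1/2}$ for $t\le1$. We have $2\eta_2+4u_2=6w+O(|h|)$, and the two modulation terms lie in the generalized kernel. So the complementary part of $w$ is bounded by $h$ in $L^2_t$ with values in the weighted space.

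The kernel part of $w$ is then determined by $\int Qw$ and $\int\chi w$. By (5.1), both are $O(\|h\|_\beta+\|e^{-a|z|/2}V_1\|_2)+o(1)\|V_2\|_\beta$. Therefore $Z:=\|V_2\|_\beta^2+\int e^{-a|z|}|V_1|^2$ satisfies
$$\int Z\lesssim\mathcal R+I_1+o(1)\int Y. \tag{5.11}$$

**Step 6: conclusion.** We have $\int_{z>-z_0}\rho|V|^2+\Pi(\mathbf Q',V)^2\lesssim Z$. So (5.4)–(5.6) give
$$\dot\omega\ge c_0Y-C\Big(Z+\kappa^2\int\rho D(V)+\|G\|_2^2+\int\rho|G|\Big).$$
Integrate, and insert (5.7), (5.11) and (5.8). This proves (5.3). It also gives $\int Y+\int Z\lesssim\delta+g$, which closes the bootstrap.

Duhamel's formula in $L^\infty_t$, with (5.9) and (5.10), gives $\|V_2\|_\beta\lesssim1$. The Sobolev inequality gives $\varphi^{1/2}|V|+|V_1|\lesssim\kappa^{-1/2}$, and hence $\|N(V)-N(V_1)\|_\beta\lesssim\kappa^{-1/2}$. The last bound in (5.9) now gives $\kappa\|\partial V_2\|_\beta\lesssim1$. This proves (5.2).

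Finally let $t_1=\infty$. Then $Y\in L^1$. For fixed $\kappa$ the energy law makes $Y$ Lipschitz, so $Y\to0$. By (5.5), $\omega$ and $\dot y$ converge to a common limit.

Since $|\partial^j\mathbf Q|\lesssim\rho$, we have $\|\rho^{-1/2}|G^\sharp|_2\|_2\lesssim_\kappa Y^{1/2}+\|G\|_2$. Together with Step 1 and (2.3), this shows that $V$ is an approximate solution with the additional weight $e^{-\mu|z|/2}$. Since $\varrho_j\rho\in L^2_{t,x}$ and the paths are Lipschitz, $|x_j-y|\to\infty$. ∎

## 6. Capturing a solitary wave

Fix a small $\delta\ll v_0$ for which Proposition 5.1 holds. Then fix $\theta>0$ with
$$4\theta<\delta^2,\qquad2C_1\theta<\delta,\qquad C_2(a^2+8\sqrt\theta)\le v_0/2 .$$
The last condition allows us to use Lemma 3.3 with $m=64\theta$ and any slope at least $v_0/2$.

In this section $U_n$ are rescaled approximate solutions on $[T_n,\infty)$ with $\kappa_n,\varepsilon_n,g_n\to0$. We assume the following speed limit.

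> **(SL)** If $\mathcal E_n(t,y)\le4\theta$ for $t_1-\frac18\le t\le t_1$, then $\int_{x>y+4(t-t_1)}e_n\le64\theta$ for all $t\ge t_1$.

A *front* is a limit $r$, as in Lemma 3.4, of space-time translates of a subsequence on an interval $(t_0,\infty)$, such that $A_\infty:=\lim_{t\to\infty}A(t)\le\theta$. Its *speed* is
$$v_*=\inf\Big\{v>0:\ \int_{x>vt}r^2\to0\text{ as }t\to\infty\Big\}.$$
By Proposition 4.3, $L(t)\ge-v_*/4$ for all $t$.

**Proposition 6.1.** If some front has speed $\bar v\ge2v_0$, then infinitely many $U_n$ shed a wave of rescaled speed at least $\bar v-2\delta$.

*Proof.* Fix $X_0$ with $\int\varphi(x-X_0)Q_\omega^2<\theta/2$ for all $\omega\in[v_0,4]$. Let $\mathcal S$ be the set of pairs $(\omega,A)\in[v_0,4]\times[0,\theta]$ with the following property. Along a subsequence there are $t_n\ge T_n+1$ and $y_n$ such that $V_n=U_n(t_n,y_n+\cdot)-(Q_\omega,Q_\omega)$ satisfies
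$$\int e^{-a|x|}e(V_n)\to0,\qquad\limsup\int\varphi\,e(V_n)\le A,\qquad\sup_{t_n-1\le t\le t_n}\mathcal E_n(t,y_n+X_0)\le2\theta .$$
A diagonal argument shows that $\mathcal S$ is compact.

**Step 1: if a front has speed $v_*\ge v_0$, then $(v_*,A_\infty)\in\mathcal S$.**

We begin with an observation. Let $\ell$ be a line of slope $v\ge v_0/2$. Suppose that on each compact interval of late times, $\int_{x>\ell}e_n\le64\theta$ for large $n$. Then $v_*\le v$.

Indeed, let $v'>v$ and let $s$ be a late time. Lemma 3.3 gives $\bar{\mathcal E}(t,X+v't)\le A(s)+o(1)$ as $X\to\infty$, uniformly for $t\ge s$. By Lemma 3.4(c), $\limsup_t\mathcal E[r](t,v''t)\le A(s)-A_\infty$ for $v''>v'$. Now let $s\to\infty$.

By Lemma 3.4(b), the hypothesis of (SL) holds at a late time for large $y$. The observation therefore gives $v_*\le4$.

Next let $v_j\uparrow v_*$. Choose $s_j\to\infty$ and lines $\ell_j$ of slope $v_j$, so far to the right that
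$$\bar{\mathcal E}(t,\ell_j(t))\le A_\infty+1/j\qquad\text{on }[s_j,s_j+j].$$
By the observation, $\bar{\mathcal E}(t,\ell_j(t))>2\theta$ at some later time. So for large $j$ and then large $n$, there is a first time after $s_j$ at which $\mathcal E_n(t,\ell_j(t))=2\theta$. This time exceeds $s_j+j$ and is bounded in $n$.

Move that point of $\ell_j$ to the origin. Choose $n=n_j$ so large that $\mathcal E_n\le A_\infty+2/j$ on the initial segment of $\ell_j$ above, and such that on the square $|t|,|x|\le j$:

- $\mathcal E_n\ge A_\infty-1/j$;
- $r_n$ is within $1/j$ of the translated $r$ in $L^\infty_tH^{-1}_x$.

By (SL), the new sequence has energy at most $64\theta$ in $x>4t$ for $t\ge0$. So it has a limit $\tilde r$ on $\mathbb R$. Apply Lemma 3.3 with $\ell=\ell_j+4$, starting at the old time $s_j+1$. For $v_0/2<v<v_*$, $X\ge0$ and $t\le0$ it gives
$$\limsup_j\mathcal E_{n_j}(t,X+vt)\le A_\infty+C_ve^{-aX+a(v_*-v)t}.$$
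Thus the new energy at infinity equals $A_\infty$ for $t\le0$. By Lemma 3.4(c),
$$\mathcal E[\tilde r](t,X+vt)\le C_ve^{-aX+a(v_*-v)t},\qquad\mathcal E[\tilde r](0,0)\ge2\theta-A_\infty\ge\theta .$$
The bound $L\ge-v_*/4$ passes to $\tilde r$. So Proposition 4.4 applies with $4K^2=v_*$ and $b<a/2$.

At a good time $\tau<0$ close to $0$ we have $\mathcal E[\tilde r](\tau,0)>\theta/2$. Hence $\tilde r(\tau)=Q_{v_*}(\cdot-x_0)$, with $x_0+X_0\ge0$. Since $\mathcal E_{n_j}(t,0)\le2\theta$ on $[\tau-1,\tau]$, the point $(\tau,x_0)$ shows that $(v_*,A_\infty)\in\mathcal S$.

**Step 2: an extremal wave never leaves the set (5.1).**

Let $(\omega_*,A_*)$ maximize $\omega-C_1A$ on $\mathcal S$. By Step 1, $\omega_*\ge\bar v-C_1\theta$. Modulate $U_n$ at the corresponding points $(t_n,y_n)$. Then $\omega_n(t_n)\to\omega_*$, $\mathcal R\to0$ and $\limsup E_0\le A_*$.

Let $t_n'$ be the first time at which an inequality in (5.1) becomes an equality. If $t_n'=\infty$ for infinitely many $n$, Proposition 5.1 finishes the proof. Suppose this is not so.

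Pass to a subsequence along which $\omega_n(t_n')\to\omega'$ and $E_1(t_n')\to A'$. By (5.2) and (5.3),
$$A'\le A_*,\qquad\omega'-C_1A'\ge\omega_*-C_1A_*. \tag{6.1}$$
In particular $\omega'\ge v_0$. For $t_n\le t\le t_n'$ we also have
$$\mathcal E_n(t,y(t)+X)\le E_1(t)+Ce^{-c_0X}+o(1).$$
This follows from (5.1) on $z<X/2$ and from (5.2) on $z>X/2$.

Move $(t_n',y(t_n'))$ to the origin. The path $y$ is increasing. So the last bound and the definition of $\mathcal S$ give $\mathcal E_n(t,X)\le3\theta$ on $[-1,0]$, for a fixed large $X$. By (SL), we obtain a front $r$ on $(-1,\infty)$ with $A(t)\le3\theta$ and $A(0)\le A'$. Let $v_*$ be its speed.

The first orthogonality condition passes to the limit and gives
$$\int Q_{\omega'}\big(r(0)-Q_{\omega'}\big)=0 .$$
The function $Q_{\omega'}^{1/2}$ is the ground state of $-\partial^2-Q_{\omega'}$, with eigenvalue $-\omega'/4$. So the quadratic form of $L(0)+\omega'/4$ vanishes on $Q_{\omega'}^{1/2}$. Hence $v_*\ge\omega'$. If equality holds, the form is nonnegative and $Q_{\omega'}^{1/2}$ is a null vector of it, which forces $r(0)=Q_{\omega'}$.

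By Step 1, $(v_*,A')\in\mathcal S$. Maximality and (6.1) now give $v_*=\omega'$ and $|\omega'-\omega_*|\le C_1\theta<\delta$. Thus $r(0)=Q_{\omega'}$, and the exit must have occurred through $\int\varphi\,e(V)=\delta^2$.

But $r_V\rightharpoonup0$ at the exit time. Lemma 3.4(c) therefore gives
$$\delta^2=\bar{\mathcal E}(0,0)-\int\varphi\,Q_{\omega'}^2\le3\theta .$$
This contradicts the choice of $\theta$. ∎

## 7. Proofs of the theorems

Let $U$ be an approximate solution, rescaled at scale $\kappa$. A *crossing* is a triple $t_1<t_2$, $y$ such that
$$\mathcal E(t,y)\le\theta\ \text{ on }[t_1-1,t_1],\qquad\mathcal E(t_2,y+t_2-t_1)\ge4\theta .$$
Call $\kappa\in2^{\mathbb Z}$ *recurrent* if there are crossings with arbitrarily large $t_1$. A recurrent scale satisfies $\theta\kappa^3\lesssim\varepsilon^2$.

For fixed $t_1$, the first condition of a crossing holds when $y$ is large. So if $\kappa$ is not recurrent, then in the original variables
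$$\limsup_{t\to\infty}\|U(t)\|^2_{H^1(x>(1+2\nu\kappa^2)t)}\lesssim\kappa^3. \tag{7.1}$$

**Proposition 7.1.** There is $\varepsilon_1>0$ with the following property. Suppose an approximate solution of size $\varepsilon_1$ has a recurrent scale, and let $\kappa$ be the largest one. Then it sheds a wave of speed at least $1+\nu v_0\kappa^2$.

*Proof.* Otherwise there are counterexamples $U_n$ with $\varepsilon_n\to0$, and hence $\kappa_n\to0$. Rescale $U_n$ at scale $\kappa_n$. Choose $T_n$ so large that $g_n\to0$ and no crossing at scale $2\kappa_n$ starts after $T_n$.

In the present variables, the functional $\mathcal E$ of scale $2\kappa_n$ is $\frac18\int\varphi(2(x-y))e_n$. The unit of time at that scale is $\frac18$, and the unit of speed is $4$. Since $\frac12\mathbf 1_{x>0}\le\varphi(2x)\le2\varphi(x)$, the absence of crossings at scale $2\kappa_n$ implies (SL).

Take a crossing at scale $\kappa_n$ with $t_1\ge T_n+1$. Slide a line of slope $\frac12$ in from the right, until the maximum of $\mathcal E_n$ along it over $[t_1,t_2]$ equals $4\theta$. Move a point where the maximum is attained to the origin. Then
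$$\mathcal E_n(0,0)=4\theta,\qquad\mathcal E_n(t,t/2)\le4\theta\ \text{ on }[t_1,0],\qquad\mathcal E_n(t,t_1/2)\le\theta\ \text{ on }[t_1-1,t_1].$$
By (SL), Lemma 3.3 applies with $\ell=t/2+4$. It gives
$$\mathcal E_n(t,X+t/4)\le\theta+Ce^{-aX+at/4}+o(1)\qquad(t_1\le t\le0,\ X\ge0).$$

Pass to a subsequence along which $t_1\to\bar t\in[-\infty,0]$. These bounds and (SL) produce a front on $(\bar t-1,\infty)$ with $A\le\theta$. There is $s<0$ with $\bar{\mathcal E}(s,s/4)\le2\theta$: take $s=\bar t-\frac12$ if $\bar t$ is finite, and $s$ very negative otherwise.

Since $\bar{\mathcal E}(0,0)=4\theta$, Lemmas 3.4(d) and 4.5 show that $L(t)\ge-v_0$ fails at some time. So the front has speed at least $4v_0$. Proposition 6.1 now contradicts the choice of the $U_n$. ∎

**Proof of Theorem 1.** Choose $\varepsilon_0$ so that $U$ has size $\varepsilon_1$. Put $U^0=U$. If $U^{j-1}$ has a recurrent scale, let $\kappa_j$ be the largest one, and apply Proposition 7.1. This gives an approximate solution
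$$U^j=U^{j-1}-\Phi_{c_j(t)}(\cdot-x_j(t)),\qquad c_j:=\lim_{t\to\infty}c_j(t)\ge1+\nu v_0\kappa_j^2 .$$
The paths separate, and (2.3) gives $\sum_j\|\Phi_{c_j}\|_{H^1}^2\lesssim\|U(0)\|_{H^1}^2$.

Fix $s>1$. If the process stops at $U^J$, then (7.1) holds for $U^J$ at every scale. So $U^J\to0$ in $H^1(x>st)$.

If it does not stop, then $c_j\to1$ and $\kappa_j\to0$. For large $J$, (7.1) at scale $2\kappa_{J+1}$ gives
$$\limsup_{t\to\infty}\|U^J\|^2_{H^1(x>st)}\lesssim\kappa_{J+1}^3,$$
and the right side tends to zero as $J\to\infty$.

Each wave with $c_j<s$ tends to zero in $H^1(x>st)$. This proves the theorem on $x>st$. The reflection symmetry gives the region $x<-st$. ∎

**Proof of Theorem 2.** The statement is invariant under $r_0\mapsto\lambda^2r_0(\lambda\,\cdot)$, $\kappa\mapsto\kappa/\lambda$. So we may assume that $\|r_0\|_2$ is small. Then the total rescaled energy is small, and (3.3) shows that $\mathcal E$ is nonincreasing along lines of slope $4$. Thus (SL) holds at all times.

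Choose $a$ so that $2v_0\le4K^2$, and let $\kappa_n\to0$. Lemma 3.4 gives a front with $r(0)=r_0$ and $A(0)=0$. By Proposition 4.3 its speed is at least $4K^2$. By Proposition 6.1, infinitely many $U_n$ shed a wave of rescaled speed at least $4K^2-2\delta$.

By Theorem 1, the speed of a shed wave must be one of the $c_j$. Since $\delta$ can be taken arbitrarily small and the sequence $\kappa_n$ is arbitrary, the theorem follows. ∎

**Proof of Theorem 3.** Write $c=1+\nu\kappa^2$ and take $\omega_*=1$. Constants may now depend on $c$. As long as (5.1) holds, (5.3) gives $\omega(t)\ge\omega(0)-Cd^2$.

Let $H=\int e$ be the conserved energy. The profile equation says that $H'(\mathbf Q_\omega)=(1+\nu\kappa^2\omega)\sigma M\mathbf Q_\omega$. Hence $\frac d{d\omega}H(\mathbf Q_\omega)$ is positive and $\approx1$. By the first orthogonality condition,
$$H(U)=H(\mathbf Q_\omega)+(1+O(\kappa^2))H(V).$$
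Conservation of $H$ and the lower bound on $\omega(t)$ give $H(V(t))+|\omega(t)-\omega(0)|\lesssim d^2$. Also $|\omega(0)-1|\lesssim d$.

So for small $d$, (5.1) holds for all $t\ge0$. This gives orbital stability forward in time, and Proposition 5.1 gives the convergence. The symmetry $(t,x)\mapsto(-t,-x)$ covers negative times. ∎
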